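# Asymptotic shape for the contact process in an i.i.d. environment throughout the supercritical phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the contact process on $\mathbb Z^d$, $d\ge2$, with i.i.d. infection and recovery rates bounded away from $0$ and $\infty$. We prove a shape theorem whenever the process survives in a slightly weakened environment. The theorem of Garet and Marchand requires every infection rate to exceed the homogeneous critical value. It follows that there is no intermediate phase of survival without linear growth, as Bramson, Durrett and Schonmann conjectured. The boundary of the survival region is not treated.

## 1. Introduction

This paper concerns the growth of the contact process when its rates are random and frozen in time. An infected site $x\in\mathbb Z^d$ recovers at rate $\delta_x$ and infects a neighbor $y$ at rate $\lambda_{\{x,y\}}$.

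Our main result is for i.i.d. rates and $d\ge2$. Suppose that survival persists under some weakening of the environment, however small. Then, almost surely on survival, the set of sites reached by time $t$, divided by $t$, converges to the unit ball of a deterministic norm.

Early work on this model looked for conditions of survival or extinction [17, 19, 22]. Bramson, Durrett and Schonmann [5] found that in dimension one there is an intermediate phase, in which the process survives but does not grow linearly. They conjectured that it does not exist when $d\ge2$.

Garet and Marchand [13] proved the shape theorem for stationary environments in which $\delta_x=1$ and all the $\lambda_e$ lie in a compact subset of $(\lambda_c(\mathbb Z^d),\infty)$. They later obtained large deviations in the same setting [14]. Under their assumption, linear growth is inherited from a homogeneous process. They identify the proof of linear growth from survival alone as the harder half of the problem.

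Chen and Yao [6] adapted the construction of Bezuidenhout and Grimmett [4] to i.i.d. environments on a half-space. Yao [26] explains why that method fails in the whole space, and raises the question whether the two critical values agree. For shape theorems in environments that evolve in time, see [23].

The difficulty is that the averaged process is not Markovian, while a fixed environment has no symmetry with which to steer the infection. A site reached by the infection need not have a typical environment around it. We show instead that a typical large box keeps the infection far longer than it needs to pass it to the next box. There are three steps.

- An exploration of the environment bounds the cost of passing from any site to any other.
- The infection returns to its starting point with a probability that decays more slowly than any power of time. Otherwise its volume would grow faster than polynomially.
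- A sharp threshold turns these returns into long lifetimes. We then find many sites far enough apart for their lifetimes to multiply, yet close enough to reinfect each other.

Several ingredients are borrowed.

- The exploration uses the last-exit idea of Grimmett and Marstrand [16].
- Lemma 6 is a space-time version of a comparison of Vanneuville [25]. We combine it with a ghost field, as in [1].
- Sharp thresholds are obtained from approximate symmetry in [12, 8, 7, 11], and are applied to the contact process in [3].
- The alternative between independent paths and likely connections is inspired by Contreras, Martineau and Tassion [7].
- The passage from growth estimates to the shape uses the essential hitting times and the ergodic theorem of [13].

We do not decide what happens on the boundary of the survival region. Extinction there would be the analogue of $\theta(p_c)=0$, and we have not been able to adapt the recent proof of that statement (see [15]). We also rely on independence, so the dependent environments of [13] are not covered.

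## 2. Model and results

### 2.1. Environment

We write $|\cdot|$ for the supremum norm and $B_n=\{x\in\mathbb Z^d:|x|\le n\}$. An environment is a family $\omega=((\lambda_e),(\delta_x))$. Under its law $\nu$, all the rates are independent, the $\lambda_e$ have a common law, and so do the $\delta_x$. Both laws have compact support in $(0,\infty)$. Larger infection rates and smaller recovery rates are called *better*.

To *weaken* $\nu$ by $\varepsilon_0$, replace each rate, independently with probability $\varepsilon_0$, by the worst value in its support. Then multiply the infection rates by $1-\varepsilon_0$.

**Definition.** The law $\nu$ is *supercritical* if, for some $\varepsilon_0>0$, the process survives with positive probability under the weakened law.

This includes all the i.i.d. environments of [13].

### 2.2. Graphical construction

Each oriented edge carries a Poisson process of arrows, and each site a Poisson process of recovery marks. Both are called *marks*. Their law is $P_\omega$, and $\mathbb P$ is its average under $\nu$. A path is *open* if it moves forward in time, jumps along arrows and avoids recovery marks. We write $(x,s)\to(y,t)$ if an open path joins these points.

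Let $\xi^A_t$ be the process started from $A$. Let $\tau^x$ be the lifetime of $\xi^x$, and $h(x)=P_\omega(\tau^x=\infty)$. Let $p^D_r(x,y)$ be the probability that $(x,0)\to(y,r)$ within $D\subset\mathbb Z^d$. We omit $D$ when $D=\mathbb Z^d$. Time reversal preserves the law of the marks, so
$$p^D_r(x,y)=p^D_r(y,x),\qquad p^D_{2r}(x,x)\ge p^D_r(x,y)^2.\tag{1}$$

The constants $c,C$ may change from line to line. We use three standard facts.

- The infection follows a prescribed path of at most $n$ steps, in time $n$, with probability at least $e^{-Cn}$.
- For $r\ge1$, it stays within distance $Cr$ of its starting point up to time $r$, except with probability $e^{-r}$.
- Suppose that trials are made at successive stopping times, each ending before the next and succeeding with conditional probability at least $p$. Then $n$ trials are made and all fail with probability at most $e^{-pn}$.

The Mecke formula, Russo's formula and the Poincaré inequality for Poisson processes can be found in [18].

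### 2.3. Essential hitting times

Let $t(y)$ be the first time at which $y\in\xi^0$. Following [13], we start an *attempt* at that time: we follow the descendants of the particle at $y$. If they die out, the next attempt starts at the first time, from then on, at which $y\in\xi^0$. The essential hitting time $\sigma(y)$ is the starting time of the attempt that never ends.

Let $\tilde\theta_y$ shift the environment and the marks by $(y,\sigma(y))$. Put
$$\overline P_\omega=P_\omega(\,\cdot\mid\tau^0=\infty),\qquad \overline{\mathbb P}=\int\overline P_\omega\,d\nu,$$
$$H_t=\{y:t(y)\le t\},\quad G_t=\{y:\sigma(y)\le t\},\quad K'_t=\{y:\forall s\ge t,\ \xi^0_s(y)=\xi^{\mathbb Z^d}_s(y)\}.$$
A tilde on a set denotes its sum with $[0,1]^d$.

### 2.4. Results and organization of the paper

**Theorem 1 (Asymptotic shape).** *Let $d\ge2$ and let $\nu$ be supercritical. Then $h(0)>0$ for almost every environment, and there is a norm $\mu$ on $\mathbb R^d$, with unit ball $A_\mu$, having the following property. For every $\epsilon>0$, $\overline{\mathbb P}$-almost surely, for all large $t$,*
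$$(1-\epsilon)A_\mu\subset\frac{\tilde K'_t\cap\tilde G_t}{t}\subset\frac{\tilde H_t}{t}\subset(1+\epsilon)A_\mu .$$
*Moreover, the process restricted to a half-space survives with positive probability.*

**Corollary 2.** *Let $d\ge2$.*

*(i) Suppose that both laws have connected support. Multiply the infection rates by $\lambda$, and let $\lambda_c(\nu)$ be the threshold for survival. Then Theorem 1 holds for every $\lambda>\lambda_c(\nu)$.*

*(ii) Let the infection rate be a constant $\lambda$. Let $\delta_x$ equal $\delta$ with probability $p$, and $\Delta>\delta$ otherwise. Then Theorem 1 holds at every $(p,\lambda)$ in the interior of the survival region.*

*Proof.* In (ii), weakening multiplies $p$ and $\lambda$ by $1-\varepsilon_0$.

For (i), let a law have support $[m,M]$, and let $\kappa>1$. Its masses on $(u/\kappa,u]$, $\kappa m\le u\le M$, are bounded below. Hence improving every rate by a factor $\kappa$ compensates, in the stochastic order, for resetting a small enough proportion of the rates. Now write $\lambda=\kappa^3\lambda_0$ with $\lambda_0>\lambda_c(\nu)$. After a time change, one factor $\kappa$ improves the infection rates, one improves the recovery rates, and one absorbs $1-\varepsilon_0$. ∎

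A sequence is *negligible* if it is $O(n^{-b})$ for every $b$. Most of the work goes into the following estimates.

**Proposition 3.** *Let $d\ge2$ and let $\nu$ be supercritical. Outside a set of environments of negligible probability, for all $x,y\in B_n$ and $C|x-y|+n^{1/10}\le t\le n$,*
$$h(x)\ge n^{-1/100},\tag{2}$$
$$P_\omega(n^{1/10}<\tau^x<\infty)\le e^{-n^c},\tag{3}$$
$$P_\omega\big(\tau^x>n^{1/10},\ y\in\xi^{\mathbb Z^d}_t\setminus\xi^x_t\big)\le e^{-n^c}.\tag{4}$$

Section 3 deduces the shape from Proposition 3. Section 4 collects three tools, Section 5 studies returns to the origin, and Section 6 constructs good blocks. Section 7 proves Proposition 3 and survival in a half-space. The Appendix proves the sharp threshold lemma.

## 3. The asymptotic shape

By (2), $1/h(0)$ has moments of all orders. By Cauchy–Schwarz, events that are negligible for $\mathbb P$ are therefore negligible for $\overline{\mathbb P}$. In this section $r=n^{1/5}$.

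**Lemma 4.** *Outside a negligible event, the following hold for all $x,y\in B_n$ and all integers $s\in[0,n]$.*

*(a) Up to time $n$, an open path from $(x,s)$ moves by at most $C(r+u)$ in time $u$.*

*(b) If $(x,s)$ has descendants at time $s+r$, it has descendants forever. In that case $(x,s)\to(y,t)$ whenever $y\in\xi^{\mathbb Z^d}_t$ and $s+C|x-y|+r\le t\le n$.*

*(c) The process $\xi^{\mathbb Z^d}$ visits $y$ in every subinterval of $[0,n]$ of length $r$.*

*Moreover, for each $y\in\mathbb Z^d$, outside an event that is negligible uniformly in $y$:*

*(d) There are at most $r$ attempts at $y$, and each failed attempt lasts at most $r$.*

*Proof.* Item (a) is the bound on the speed. Item (b) at integer times follows from (3) and (4). A discrepancy at $y$ persists until the next integer time with probability at least $c$, so the strong Markov property extends (b) to real times. Item (d) follows from (2), (3) and translation invariance.

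For (c), run the time-reversed process from $y$, and restart it at $y$ whenever it dies. By (2) and (3), outside a negligible event, one of the first $n^{1/20}$ runs is infinite and starts within time $n^{3/20}$. Apply this from each integer time. ∎

In particular, $\sigma(y)$ is finite $\overline{\mathbb P}$-almost surely. Under $\overline P_\omega$, the marks shifted by $(y,\sigma(y))$ are independent of $\sigma(y)$ and have the law $\overline P_{y.\omega}$, where $y.\omega$ is the translated environment. This is [13, Lemma 8], whose proof is the strong Markov property at the start of each attempt. Hence $\tilde\theta_y$ preserves $\overline{\mathbb P}$.

**Lemma 5.** *We have $\overline{\mathbb E}\sigma(y)^2<\infty$ for each $y$, and*
$$\sup_{x,y}\overline{\mathbb E}\Big[\big((\sigma(x+y)-\sigma(x)-\sigma(y)\circ\tilde\theta_x)^+\big)^2\Big]<\infty.\tag{5}$$
*Almost surely, for all large $y$ and all $|y'|\le2|y|$,*
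$$y'\in G_u\cap K'_u\quad\text{for }u=t(y)+C|y-y'|+|y|^{1/2}.\tag{6}$$

*Proof.* Suppose that (d) holds at $y$, and that $\xi^0$ visits $y$ in each subinterval of $[S,S+3r^2]$ of length $r$. Then $\sigma(y)\le S+3r^2$. We use this three times.

First apply (b) and (c) to the point $(0,0)$. For $n\ge C|y|$ we get $\sigma(y)\le C|y|+4r^2$ outside a negligible event. This gives the second moment.

Next, $x+y$ is infected at time $\sigma(x)+\sigma(y)\circ\tilde\theta_x$, and the configuration seen from there has law $\overline{\mathbb P}$. Apply (b) and (c) to that configuration. The difference in (5) is then at most $4r^2$, outside an event that is negligible uniformly in $x,y$.

Finally, take for $n$ a large multiple of $|y|$. An open path from the origin to $(y,t(y))$ contains a point $(x,s)$ with $s$ an integer in $[t(y)-2r,t(y)-r]$. By (a), $|x-y|\le Cr$. Apply (b) and (c) to $(x,s)$, and apply (b) also at all larger scales. Borel–Cantelli gives (6). ∎

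We use the following case of [13, Theorem 23]. Let the maps $\theta_n$ preserve a probability measure. Let $f_n\ge0$ be integrable, with $f_{n+p}\le f_n+f_p\circ\theta_n+r_{n,p}$ and $\sup_{n,p}E(r_{n,p}^+)^2<\infty$. Then $Ef_n/n$ converges, and $E\liminf f_n/n\ge\lim Ef_n/n$.

*Proof of the shape statement in Theorem 1.* Take $f_n=\sigma(nx)$. By (5), $\mu(x)=\lim\overline{\mathbb E}\sigma(nx)/n$ exists, and $\overline{\mathbb E}\liminf\sigma(nx)/n\ge\mu(x)$.

For fixed $k$,
$$t(nkx)\le\sum_{j<n}\sigma(kx)\circ\tilde\theta_{kx}^{\,j}.$$
Under $\overline P_\omega$ the terms are independent, with the laws of $\sigma(kx)$ in the translated environments. By Kolmogorov's strong law and Birkhoff's theorem, their average tends to $\overline{\mathbb E}\sigma(kx)$. Using (6) and letting $k\to\infty$, we get $\limsup\sigma(nx)/n\le\mu(x)$. Hence $\sigma(nx)/n$ and $t(nx)/n$ tend to $\mu(x)$ almost surely.

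The function $\mu$ is homogeneous over $\mathbb N$ and subadditive by (5). It is even by the symmetry of $\nu$, and at least $c|x|$ by (a). It therefore extends to a norm.

By (6), convergence in rational directions gives $t(y)=\mu(y)+o(|y|)$. By (6) again, the time at which $y$ enters $G_\cdot\cap K'_\cdot$ has the same asymptotics. The inclusions follow. ∎

## 4. Three tools

### 4.1. Levels

Suppose that the process survives when $\nu$ is weakened by $\varepsilon_0$. Round each infection rate up, and each recovery rate down, to a power of $e^{\varepsilon_0/4}$. Then weaken by $\varepsilon_0$. The resulting environment $\omega^0$ takes finitely many values, and its averaged survival probability $\theta$ is positive.

Let $\omega^s$ be obtained by *upgrading* each rate of $\omega^0$ to its best value, independently with probability $s$. We couple these environments monotonically. To *accelerate by $s$* means to multiply the infection rates by $e^s$ and the recovery rates by $e^{-s}$. *Level $s$* is $\omega^s$ accelerated by $s$.

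Fix $\varepsilon>0$ so small that two conditions hold.

- $7\varepsilon$ is at most $\varepsilon_0$ times the mass of the best rounded value, for both laws.
- $(1-\varepsilon_0)e^{\varepsilon_0/2+14\varepsilon}\le1$.

Then $\nu$ dominates level $7\varepsilon$, after a linear change of time that we ignore. Constants may depend on $\varepsilon$.

### 4.2. Conditioning on the absence of a path

**Lemma 6.** *Fix an environment and $0<\gamma\le1$. Let $E$ be the event that some path in a given family, within a bounded time interval, is open. Let $\pi(v,r)$ be the probability that some open path from $(v,r)$ is a final portion of a member of the family.*

*Conditionally on $E^c$, the recovery marks in the region $\{\pi\le\gamma/2\}$, together with the arrows pointing into it, dominate those of the process accelerated by $-\gamma$.*

*The endpoints of the paths may be required to belong to an independent Poisson process. By time reversal, the lemma also holds for initial portions and for arrows leaving the region.*

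*Proof.* We may work in a finite box. Let $M$ be the conditional probability of $E^c$ given the marks before time $r$. Let $M^z$ be the same quantity with an extra mark $z$ at time $r$. Conditioning on $E^c$ multiplies the intensity of $z$ by the predictable factor $M^z/M$.

Let $F$ be the decreasing event that no final portion from $(v,r)$ is open. It is independent of the past and has probability $1-\pi(v,r)$.

If $z$ is an arrow into $v$, then $E^c\cap F$ implies that $E^c$ holds with $z$ added. Harris' inequality gives $M^z\ge(1-\pi)M$. If $z$ is a recovery mark at $v$, the same argument gives $M\ge(1-\pi)M^z$.

Since $1-\gamma/2\ge e^{-\gamma}$, the coupling follows by thinning. ∎

### 4.3. A sharp threshold

**Lemma 7.** *Let $s\in[\varepsilon,6\varepsilon]$ and let $N$ be large. In the two settings below, an increasing event $\mathcal A$ satisfies*
$$P_s(\mathcal A)\ge N^{-a}\ \Longrightarrow\ P_{s+\varepsilon}\Big(\bigcup_{|j|\le N}\mathcal A_j\Big)\ge1-N^{-a}.$$

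*(i) $P_s$ is the law of $\omega^s$, the event depends on finitely many rates, and $\mathcal A_j$ is its translate by $je_1$. Here $a\in(0,1]$ is a constant.*

*(ii) $P_s$ is the law of the marks in a fixed environment accelerated by $s$, and $\mathcal A_j$ is the translate of $\mathcal A$ by $j$ in time. The event is determined by the connections between points at integer times, within a space-time box of size at most $Ct$. Here $N\le t$ and $a=c/\log\log t$.*

The proof is in the Appendix.

### 4.4. The cost of joining two sites

Let $T(L)$ be the least integer such that, at level $0$, the process from the origin reaches distance $L$ by time $T(L)$ with averaged probability at least $\theta/2$. It is finite and nondecreasing in $L$.

**Lemma 8.** *Let $2\le L\le M$, $x,y\in B_M$ and $n\ge C(M/L+\log L)$. At level $0$, with probability at least $1-e^{-cn}$, there is an integer $r\le CnT(L)$ such that*
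$$p_r^{B_{CM}}(x,y)\ge(MT(L))^{-Cn}.$$
*The constant in $B_{CM}$ depends only on $d$.*

*Proof.* Write $T=T(L)$ and $Q=B_{CM}$. Put $\beta=c'/(|Q|^2T)$, with $c'$ small.

We grow sets $R_0=\{x\}\subset R_1\subset\cdots\subset Q$. At stage $j$, start from $R=R_{j-1}$. Call $w\in R$ *likely* if $x$ infects it within $R$, by time $j(T+3)$, with probability at least $\beta^j$. Add to $R$ a neighbor in $Q\setminus R$ of a likely site, and repeat as long as possible. The final set is $R_j$. It has three properties.

1. Only rates inside $R_j$ have been examined.
2. Every site of $R_j$ is infected by time $j(T+3)+1$ with probability at least $c\beta^j$.
3. The process in $Q$ leaves $R_j$ by time $j(T+3)$ with probability at most $|Q|\beta^j$.

Let $u\in R_j$ be closest to $y$, at Euclidean distance $\Delta>d^{3/2}$. Put $\ell=\min(L,\lfloor\Delta/d^{3/2}\rfloor)$. Split each face of $u+B_\ell$ into its $2^{d-1}$ orthants. Let $F$ be the piece that lies in the direction of the largest coordinate of $y-u$ and has the signs of $y-u$. Its points are within distance $\Delta-\ell/(2\sqrt d)$ of $y$, so $F\cap R_j=\emptyset$.

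Resample the examined rates. In the resulting i.i.d. environment, by symmetry, $u$ infects $F$ within $u+B_\ell$ by time $T$ with averaged probability at least $c_0=\theta/(d2^{d+1})$. Such a path leaves $R_j$ for a last time.

Let $h^*$ be the largest probability, over the outer neighbors $v$ of $R_j$, that $v$ infects $F$ within $Q\setminus R_j$ by time $T$. It does not depend on the resampled rates. Counting the possible last arrows gives
$$E\big[\min(1,C|Q|Th^*)\mid\text{examined rates}\big]\ge c_0.$$
So $h^*\ge c/(|Q|T)$ with conditional probability at least $c_0/2$.

In that case, by property 2, $x$ infects $F$ in the original environment, by time $(j+1)(T+3)$, with probability at least $c\beta^j/(|Q|T)>|Q|\beta^{j+1}$. By property 3, $R_{j+1}$ meets $F$.

After $C(M/L+\log L)$ such successes, the distance to $y$ is bounded. They occur within $n$ stages, except with probability $e^{-cn}$. Then $y$ is infected by time $CnT$ with probability at least $c\beta^n$. Some integer time carries a fraction $c/(nT)$ of this probability. ∎

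## 5. Returns to the origin

Put $\phi(r)=e^{-\sqrt{\log r}}$.

**Proposition 9.** *At level $2\varepsilon$, with positive probability, $\max_vp_r(0,v)>\phi(r)$ for arbitrarily large $r$.*

*Proof.* Put $\theta_1=\theta/2$. The set $S_0$ of sites whose survival probability at level $0$ is at least $\theta_1$ has density at least $\theta_1$.

Call $y$ *dispersive* in an environment if, after acceleration by $2\varepsilon$, we have $p_r(y,v)\le\phi(r)$ for all $v$ and all $r\ge t_0$. This is a decreasing property. Suppose that the proposition is false. Then, for all large $t_0$, the dispersive sites of $\omega^{2\varepsilon}$ have density at least $1-\theta_1/4$. Set
$$\log t=(\log t_0)^{4d+4},\quad J=\lceil(d+2)\log t\rceil,\quad\gamma=\varepsilon/J,$$
$$m=\lfloor\phi(t_0)^{-1/2}\rfloor,\quad R=\lceil(\log t_0)^2\rceil.$$

*Planting boxes.* The homogeneous process with the best rates, accelerated by $\varepsilon$, is strictly supercritical. Started from a full cube of side $R$ and restricted to it, it lives for a time $e^{cR}$ with probability tending to one [20, Theorem I.3.9]. So some site of the cube survives that long with probability at least $1/(2R^d)$. By (1), there is a cube $\Lambda\ni0$ of side $R$ such that, for these rates,
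$$p^\Lambda_r(0,0)\ge R^{-5d}\qquad(r\le t_0^2).\tag{7}$$

Let $b$ be the number of rates in $\Lambda$, and $q=(\gamma/b)^b$. Starting from $\omega_0=\omega^0$, define $\omega_{j+1}$ from $\omega_j$ as follows. *Select* each site $y$ independently with probability $q$, and upgrade all the rates in $y+\Lambda$ for each selected $y$.

This is dominated by independent upgrades of probability $\gamma$. To see it, give each pair formed by a translate of $\Lambda$ and a rate in it an independent bit of mean $\gamma/b$. Select $y$ when all the bits of $y+\Lambda$ equal $1$. Thus $\omega^{2\varepsilon}$ dominates $\omega_J$.

Let $p^{(j)}$ refer to $\omega_j$ accelerated by $\varepsilon+j\gamma$, and set
$$V_j(y)=\sum_w\int_0^{(3j+1)t}p_r^{(j)}(y,w)\,dr,\qquad S_j=\{y\in S_0:V_j(y)\ge e^j\}.$$
For $j=0$ this agrees with the definition of $S_0$.

Fix $j<J$. Let $S$ be the set of sites of $S_j$ that are dispersive in $\omega_j$. Let $S'$ be the set of sites of $S$ selected at the next step. We prove that
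$$S\setminus S_{j+1}\ \text{ has density at most }\theta_1/(4J).\tag{8}$$
This implies that $S_J$ has positive density. But $V_J\le C(Jt)^{d+1}<e^J$ by the bound on the speed, a contradiction.

Below, $P$ refers to $\omega_j$ accelerated by $\varepsilon+(j+1)\gamma$.

*Step 1: a site of $S'$ produces a large volume.* Fix $y\in S'$ and a point $(w,r)$. For $i<m$ with $it_0\le r$, let $F_i=\{(y,it_0)\to(w,r)\}$.

A point at a time later than $it_0$ is reached from $\{(y,i't_0):i'<i\}$ with probability at most $m\phi(t_0)\le\gamma/2$. By the reversed form of Lemma 6,
$$P\Big(\bigcap_iF_i^c\Big)\le\prod_i\big(1-p^{(j)}_{r-it_0}(y,w)\big).$$
The sum of the terms $p^{(j)}_{r-it_0}(y,w)$ is at most $2$, so $P(\bigcup_iF_i)$ is at least a third of this sum.

Now work in $\omega_{j+1}$. The event that $i$ is the largest index for which $F_i$ occurs depends only on the marks after time $it_0$. It is thus independent of $\{(y,0)\to(y,it_0)\}$. By (7),
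$$p_r^{(j+1)}(y,w)\ge\tfrac13R^{-5d}\sum_ip^{(j)}_{r-it_0}(y,w).$$
Hence the process from $y$ has expected space-time volume at least $\frac13mR^{-5d}e^j$ by time $(3j+2)t$.

*Step 2: most sites of $S$ reach $S'$.* Let $\mathcal G$ be an independent Poisson process on $S'\times\mathbb R_+$, of rate $\rho=16J/(\theta_1^2qt)$. Let $Z$ be the set of sites whose process hits $\mathcal G$ by time $t$ with $P$-probability greater than $\gamma/2$.

Take $w\notin Z$, and let $E$ be the event that its process hits $\mathcal G$ by time $t$. We compute the probability of exactly one hit by the Mecke formula, and then apply Lemma 6:
$$1\ge\rho\sum_{y\in S'}\int_0^tP\big((w,0)\to(y,r),\,E^c\big)\,dr\ge\frac\rho2\sum_{y\in S'}\int_0^tp_r^{(j),Z^c}(w,y)\,dr.$$
The last sum is zero for $w\in Z$. By (1) and stationarity,
$$\mathbb E\Big[\mathbf 1_{\{0\in S'\}}\int_0^t\sum_wp_r^{(j),Z^c}(0,w)\,dr\Big]\le\frac2\rho.$$

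Consider the event that $0\in S'$ and that the process of $p^{(j)}$ survives within $Z^c$ until time $t$ with probability at least $\theta_1/2$. By the last inequality, this event has probability at most $4/(\theta_1\rho t)=q\theta_1/(4J)$.

Suppose that $0\in S'$ and that this event fails. The process then hits $Z$ by time $t$ with probability at least $\theta_1/2$. So it hits $\mathcal G$ by time $2t$ with $P$-probability at least $\theta_1\gamma/4$. Since $0$ is dispersive, the points of $\mathcal G$ above $0$ contribute at most
$$\rho\Big(t_0+\int_{t_0}^{2t}\phi\Big)\le CJ\phi(t)/q=o(\gamma).$$
Here we used $\log(1/q)\le CR^d\log\log t_0=o(\sqrt{\log t})$. Therefore
$$P(\text{the process from $0$ hits }S'\setminus\{0\}\text{ by time }2t)\ge\theta_1\gamma/8.\tag{9}$$

The event that $0\in S$ and (9) fails is independent of whether $0$ is selected. Its probability is thus at most $\theta_1/(4J)$.

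When (9) holds, Step 1 and the strong Markov property give
$$V_{j+1}(0)\ge\theta_1\gamma mR^{-5d}e^j/24\ge e^{j+1},$$
because $m$ exceeds every power of $\log t_0$. This proves (8). ∎

We now choose the scales used in Section 6. From here on, $a$ is the constant of Lemma 7(i).

**Lemma 10.** *There are arbitrarily large multiples $t$ of $4$, and integers $N\le L\le Ct$ with $N\le(\log t)^C$ and $N\to\infty$, such that the following hold with $k=\lfloor N^{a/10}\rfloor$.*

*(a) $\log L\le k$ and $\log(kLT(L))=o(k\log t/\log\log t)$.*

*(b) At level $3\varepsilon$, with probability at least $N^{-a}$,*
$$\sum_{t/2\le n\le2t}p_n^{B_L}(0,0)\ge te^{-3\sqrt{\log t}}.$$

*(c) At level $0$, with probability at least $1-N^{-a}$, for every $|j|\le N$ there is an integer $r\le t/2$ with $p_r^{B_L}(0,je_1)\ge e^{-(\log t)^{2/3}}$.*

*Proof.* Put $A=40d/a$.

*Case 1: $\log T(L)\ge(\log L)^A$ for infinitely many $L$.* For such an $L$, let $t$ be the largest multiple of $4$ strictly below $T(L)$. At level $0$, the process stays alive within $B_L$ until time $t$ with averaged probability at least $\theta/2$. In particular $\log t\le CL^d$.

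With probability at least $\theta/4$, the quenched probability of this event is at least $\theta/4$. Then (1) gives $p_n^{B_L}(0,0)\ge cL^{-2d}$ for all $n\le2t$.

Take $N=\lfloor(\log t)^{1/(2d)}\rfloor$. Then (b) holds, and so does (a), since $k\asymp(\log t)^{2/A}$. Item (c) follows by prescribing a path.

*Case 2: $\log T(L)\le(\log L)^A$ for all large $L$.* We use Proposition 9, (1) and Borel–Cantelli. For infinitely many $t=2^j$, with probability at least $j^{-2}$ at level $2\varepsilon$, some $r\in[t,2t]$ satisfies $p_r(0,0)\ge\phi(t)^2$.

Multiplying all the rates by a number in $[1,e^\varepsilon]$ is a time change, and it is dominated by acceleration by $\varepsilon$. So at level $3\varepsilon$ we have $p_n(0,0)\ge\phi(t)^2$ for all $n\in[e^{-\varepsilon}r,r]$.

Take $L=Ct$ and $N=\lceil(\log t)^{10(A+3)/a}\rceil$. The bound on the speed gives (b). Item (a) holds since $k\asymp(\log t)^{A+3}$. For (c), apply Lemma 8 with both scales equal to $N$ and $n=\lceil(\log\log t)^2\rceil$. ∎

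## 6. Construction of good blocks

Fix $t,L,N,k$ as in Lemma 10, with $t$ large, and put $\ell=\lfloor t^{1/(20d)}\rfloor$. Let $e^{-g}$ be the threshold of Lemma 7(ii) for translations of size at most $\lfloor\ell/2\rfloor$. Thus $g\asymp\log t/\log\log t$. Set
$$\alpha=e^{-(\log t)^{3/4}},\qquad\eta=e^{-g/10},\qquad U=\lceil t/\eta\rceil.$$
Every power of $k$ is $o(1/\alpha)$, and every power of $1/\alpha$ is $o(1/\eta)$.

### 6.1. A long lifetime at one site

Fix an environment, a site $x$ and a set $D\subset x+B_{2L}$. A *visit* is an integer time at which a path is at $x$. A path is *tame* if it stays in $D$, ends with a visit, and never runs for more than $4t$ without a visit.

Let $\mathcal S(\xi,u)$ be the event that some open tame path starts from $\xi\times\{0\}$ and ends at a time at least $u$. By stopping at the first such visit, we may take these paths to end by time $u+4t$.

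**Lemma 11.** *Suppose that, at acceleration $3\varepsilon$,*
$$\sum_{t/2\le n\le3t}p_n^D(x,x)\ge\alpha t/2.\tag{10}$$
*Then, at acceleration $5\varepsilon$, with probability at least $\alpha/20$, the process in $D$ started from $x$ is at time $3t$ in a configuration $\xi$ such that*
$$P(\mathcal S(\xi,2U))\ge1-\eta^2.\tag{11}$$

*Proof.* Let $Y$ be the set of integers $n$ such that $(x,n)\to(x,n')$ within $D$ for at least $\alpha t/4$ integers $n'\in[n+t/2,n+3t]$. By (10), $P(0\in Y)\ge\alpha/12$. By Lemma 7(ii), at every acceleration $s\ge4\varepsilon$,
$$P_s\big(Y\cap(n,n+\ell+1]=\emptyset\big)\le e^{-g}.\tag{12}$$

For $1\le j\le\ell+1$, the process is alive in $D\cap(x+B_{C\ell})$ at time $j/2$ with probability at least $\alpha/13$. So (1) gives
$$p_j^D(x,x)\ge\beta:=c\alpha^2\ell^{-2d}.$$

Let $X$ be the set of integers $n$ such that an open tame path joins $(x,0)$ to $(x,n)$. Put $I_i=[it/4,(i+1)t/4)$, and extend it to the right by $\ell+1$ to obtain $I_i^+$. Define
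$$\mathcal D_i=\{\#(X\cap I_i)\ge\alpha t/50\},\qquad\mathcal E_i=\{X\cap Y\cap I_i^+\ne\emptyset\}.$$
The event $\mathcal E_i$ implies $\mathcal D_{i'}$ for some $i'\in[i+2,i+13]$. We show that, conversely, $\mathcal D_i\setminus\mathcal E_i$ is unlikely.

Call $(n,n')$ a *near miss* if $n\in X\cap I_i$, $n'\in Y$ and $0<n'-n\le\ell+1$. This event depends only on the marks outside the time slab $(n,n')$.

Let $\varpi$ be the conditional probability of $\mathcal E_i$ given those marks. On a near miss we have $\varpi\ge\beta$, since a connection from $(x,n)$ to $(x,n')$ produces $\mathcal E_i$. The Poincaré inequality in the slab gives
$$P_s(\text{near miss at }(n,n'),\ \mathcal E_i^c)\le\beta^{-1}E_s[\varpi(1-\varpi)]\le\beta^{-1}E_s[\#\text{ marks in the slab pivotal for }\mathcal E_i].$$

Each mark lies in at most $(\ell+1)^2$ of these slabs. By Russo's formula, the expected total number of pivotal marks is $\partial_sP_s(\mathcal E_i)$.

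On $\mathcal D_i$, each of the points of $X\cap I_i$ either starts a near miss or realizes the event in (12). By Markov's inequality,
$$P_s(\mathcal D_i\setminus\mathcal E_i)\le\frac{C}{\alpha t}\Big(te^{-g}+\frac{(\ell+1)^2}{\beta}\,\partial_sP_s(\mathcal E_i)\Big)\le\frac{Ce^{-g}}{\alpha}+t^{-1/2}\,\partial_sP_s(\mathcal E_i).$$

Let $i_*=\lceil e^{g/4}\rceil$. Choose $s\in[4\varepsilon,5\varepsilon]$ such that $\sum_{i\le i_*}\partial_sP_s(\mathcal E_i)\le(i_*+1)/\varepsilon$. Then, outside an event of probability $e^{-g/2}$, $\mathcal D_i$ implies $\mathcal E_i$ for all $i\le i_*$. Outside this event, $0\in Y$ forces $X$ to contain a point beyond $2U+3t$.

The event $\{0\in Y\}$ is determined by time $3t$. By the Markov property at that time, the probability that it occurs and (11) fails is at most $e^{-g/2}/\eta^2=o(\alpha)$. This proves the lemma at acceleration $s$, hence at acceleration $5\varepsilon$. ∎

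### 6.2. Multiplying lifetimes

Put $M=30kL$ and $W=k^2g/10$.

**Lemma 12.** *With probability tending to one, the rates in $B_M$ are such that there are a site $x_*\in B_M$ and an increasing family $\mathcal L$ of nonempty subsets of $B_M$ with the following properties. Both concern the process in $B_M$ at level $7\varepsilon$.*

*(i) From $x_*$, it enters $\mathcal L$ by time $U$ with probability at least $\alpha/40$.*

*(ii) From any $\xi\in\mathcal L$, it is in $\mathcal L$ at some integer time in $[1,2U]$ with probability at least $1-2e^{-W}$.*

*Proof. Step 1: the grid.* Say that $x$ is *linked* to $y$ if the process in $x+B_{6L}$ started from $x$ reaches $y$ by time $7t$ with probability at least $\alpha^2$. Call $z$ *close* if, at level $6\varepsilon$, $0$ is linked to $z$ with probability at least $N^{-a}$.

The set of close vectors contains $e_1$, lies in $B_{6L}$, and has the symmetries of the lattice. Let $r$ be the largest norm of a close vector. Then no vector of norm at least $2r$ is close. On the other hand, each $\pm2re_i$ is the sum of two close vectors, obtained from each other by reflections.

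Let $x_1,\dots,x_{k^2}$ be the points of $2r\{0,\dots,k-1\}^2\times\{0\}^{d-2}$. Order them so that consecutive points are neighbors in this grid. With probability $1-O(k^4N^{-a})=1-o(1)$, the following three properties hold.

- **(P1)** At level $6\varepsilon$, no $x_i$ is linked to another $x_j$.
- **(P2)** In $\omega^{6\varepsilon}$ accelerated by $3\varepsilon$, every $x_i$ satisfies $\sum_{t/2\le n\le3t}p_n^{x_i+B_{2L}}(x_i,x_i)\ge\alpha t$.
- **(P3)** At level $7\varepsilon$, each $x_i$ reaches each of its grid neighbors within $B_M$, by time $16t$, with probability at least $\alpha^6$.

Property (P1) is a union bound.

For (P2), Lemma 7(i) shows that the event of Lemma 10(b) holds in $\omega^{4\varepsilon}$ at some point $x_i+je_1$ with $|j|\le N$. Lemma 10(c) and (1) lead from $x_i$ to that point and back.

For (P3), let $z$ be close. By Lemma 7(i), some $x+je_1$ is linked to $x+z+je_1$ at level $7\varepsilon$. Lemma 10(c), applied at both ends, shows that $x$ reaches $x+z$ by time $8t$ with probability at least $\alpha^3$. We use this twice.

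*Step 2: separating the sites.* Let $\pi_j(v)$ be the probability, at level $6\varepsilon$, that $v$ infects $x_j$ within $x_j+B_{2L}$ by time $4t$. Set
$$D_i=\{v\in x_i+B_{2L}:\ \pi_j(v)\le\varepsilon/(2k^2)\text{ for all }j\ne i\}.$$

By (P1) and the strong Markov property, the process in $x_i+B_{2L}$ started from $x_i$ leaves $D_i$ by time $3t$ with probability at most $2k^4\alpha^2/\varepsilon\le\alpha/6$. With (P2), this gives (10) for $x_i$ and $D_i$ in the environment $\omega^{6\varepsilon}$.

Let $\mathcal S_i$ be the events of Section 6.1 for $x_i$ and $D_i$. Let $P^-$ refer to $\omega^{6\varepsilon}$ accelerated by $5\varepsilon$. Define
$$\mathcal L=\{\xi\subset B_M:\ P^-(\mathcal S_i(\xi,U))\ge1-\eta\text{ for all }i\}.$$

A final portion of a tame path for $x_j$ reaches $x_j$ within time $4t$. So, for the event $\bigcup_{j<i}\mathcal S_j(\xi,U)$ at level $6\varepsilon$, the function $\pi$ of Lemma 6 is at most $\sum_{j<i}\pi_j\le\varepsilon/2$ on $D_i$. We apply that lemma successively for $i=2,\dots,k^2$. For $\xi\in\mathcal L$, at level $6\varepsilon$ and hence at level $7\varepsilon$, we get
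$$P\Big(\bigcap_i\mathcal S_i(\xi,U)^c\Big)\le\eta^{k^2}=e^{-W}.\tag{13}$$

*Step 3: entering $\mathcal L$.* Say that $x_i$ is *ignited* at an integer time if the configuration satisfies (11) for $\mathcal S_i$ under $P^-$. Starting from any $x_j$, that site is ignited at time $3t$ with probability at least $\alpha/20$.

Once $x_i$ is ignited, it is visited in every interval of length $4t$ during a time $2U$, except with probability $\eta^2$. By (P3) and Lemma 11, each visit offers a trial to ignite a given grid neighbor. The trial lasts at most $20t$ and succeeds with probability at least $\alpha^8$. So the neighbor is ignited within time $t\alpha^{-9}$, except with probability $2\eta^2$.

Hence, given the first ignition, all the sites are ignited by time
$$U_1=\lceil k^2t\alpha^{-9}\rceil+3t\le U,$$
except with probability $2k^2\eta^2$.

By (11) and Markov's inequality, an ignited site $x_i$ satisfies $P^-(\mathcal S_i(\xi,U))\ge1-\eta$ for the configuration $\xi$ at time $U_1$, except with probability $\eta$. Therefore, from any $x_j$, the process is in $\mathcal L$ at time $U_1$ with probability at least $\alpha/40$. This proves (i), with $x_*=x_1$.

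*Step 4: returning to $\mathcal L$.* Start from $\xi\in\mathcal L$. Outside the event in (13), some $x_i$ is visited every $4t$ up to time $U$. This allows at least $U/(3U_1)$ trials of Step 3. They all fail with probability at most $\exp(-\alpha U/(120U_1))\le e^{-W}$. ∎

### 6.3. The blocks

For $z\in\mathbb Z^d$, let $Q_z=Mz+B_M$ and $Q_z^+=Mz+B_{C_dM}$, where $C_d$ is a large constant depending only on $d$.

**Proposition 13.** *For every $\epsilon>0$ there are $M$ and $T_*$ with the following properties at level $7\varepsilon$.*

*Each $z$ is* good *with probability at least $1-\epsilon$, and this event depends only on the variables in $Q_z^+$. Each good $z$ has an increasing family of* ready *subsets of $Q_z$, which contains $Q_z$ but not $\emptyset$.*

*From a ready set of $z$, with probability at least $1-\epsilon$, the process in $Q_z^+$ is at time $T_*$ ready for every good $z'$ equal or adjacent to $z$.*

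*Proof.* Call $z$ good if two conditions hold.

- The translate of Lemma 12 holds in $Q_z$, with a family $\mathcal L_z$.
- Every site of $Mz+B_{2M}$ reaches every other within $Q_z^+$, by time $e^{W/100}$, with probability at least $e^{-W/100}$.

Apply Lemma 8 with $n=Ck$, and take a union bound over pairs of sites. By Lemma 10(a), $k\log(MT(L))=o(W)$. So $z$ is good with probability tending to one.

Let $T_*=\lceil e^{W/2}\rceil$. Call a set ready if the process in $Q_z$ started from it survives until time $T_*$ with probability at least $1-\epsilon/2$.

Start from a ready set. As long as the process is alive in $Q_z$, it can make a trial to enter $\mathcal L_{z'}$. The trial lasts at most $e^{W/10}$ and succeeds with probability at least $e^{-W/10}$. So, except with probability $\epsilon/2+o(1)$, all the families $\mathcal L_{z'}$ in question are entered before time $T_*$.

From $\mathcal L_{z'}$, by Lemma 12(ii), the process in $Q_{z'}$ survives for a time $2T_*$, except with probability $4T_*e^{-W}=o(1)$. By Markov's inequality, it is ready at time $T_*$ with probability $1-o(1)$. The same bound shows that $Q_z$ is ready. ∎

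## 7. Uniform controls of the growth

We couple the environment of law $\nu$ so that it is better than level $7\varepsilon$. Fix $\epsilon$ small in Proposition 13. From now on, $M$ and $T_*$ are constants, and a *period* is a time interval of length $T_*$.

The range of dependence between blocks does not depend on $\epsilon$. By [21], after discarding some good blocks, we may assume that goodness is i.i.d. with density close to one. Again by [21], along any self-avoiding path of good blocks, the ready blocks dominate an oriented site percolation with steps $-1,0,1$ and density close to one.

We use standard contour estimates for this percolation on $\{0,\dots,m\}\times\mathbb N$, started from $0$ (see [9, 10]).

- **(O1)** If $m<\infty$, it reaches $m$ by time $Cm$ with probability at least $c$. If $m\ge\ell$, it is alive at time $\ell$ with probability at least $c$.
- **(O2)** If $m=\infty$, it is alive at time $\ell$ but eventually dies with probability at most $Ce^{-c\ell}$.
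- **(O3)** Let $\ell\le m$ and $Cm\le j\le n$, and let $I$ be an interval of at least $\ell$ sites. The probability that it is alive at time $\ell$, but occupies less than $9/10$ of $I$ at time $j$, is at most $n^Ce^{-c\ell}$.

Good blocks percolate in a half-plane. So (O1) and (O2) prove the last assertion of Theorem 1.

*Proof of Proposition 3.* Let $\ell=\lfloor n^{1/50}\rfloor$, and let $\mathcal C$ be the infinite cluster of good blocks. Outside a negligible set of environments, the following hold for blocks in $B_{n^2}$.

- Any two blocks $z,z'\in\mathcal C$ are joined in $\mathcal C$ by a path of length at most $C|z-z'|+\ell$.
- Every block is joined to $\mathcal C$ by a path of length at most $\ell$ that contains at most $(\log n)^{2/3}$ bad blocks.

The first property is the chemical distance estimate of [2].

For the second, work in a coordinate plane through the block. If every infinite path from it meets more than $j$ bad blocks, it is surrounded by $j$ disjoint bad $*$-circuits. The $i$-th of these has length at least $i$, so Peierls' argument bounds the probability by $Ce^{-cj^2}$. This is negligible for $j$ of order $(\log n)^{2/3}$. Moreover, outside a negligible event, the finite good clusters of these planes have diameter at most $(\log n)^2$. This bounds the length of the path.

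*The restart procedure.* A trial starts from an infected site at the beginning of a period. It first tries to make a block of $\mathcal C$ ready, by following a path with few bad blocks. Good stretches are crossed using (O1). Bad blocks are crossed by filling the next block in one period, which has probability at least $c$.

The trial then follows the oriented percolation along a prescribed path in $\mathcal C$ that has at least $\ell$ steps. It succeeds if this percolation is alive after $\ell$ periods.

A trial lasts at most $C\ell$ and succeeds with probability at least $\exp(-C(\log n)^{2/3})$. Hence, except with probability $e^{-n^c}$, a process that is alive at time $C\ell^2$ has made a successful trial among its first $\ell$. This trial starts within distance $C\ell^2$ of the initial site.

*Estimates (2) and (3).* Prescribe infinite paths, and use (O2).

*Estimate (4).* Suppose that $y\in\xi_t^{\mathbb Z^d}$. Run the restart procedure for the time-reversed process from $(y,t)$, during a time $t_1=C\ell^2$, prescribing paths of $2\ell$ steps. By (O3), except with probability $e^{-n^c}$, this process ends up ready on $9/10$ of some such path $\Gamma$. The path lies within distance $C\ell^2$ of $y$.

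Condition on the marks after time $t-t_1$, and run the procedure for $\xi^x$. Prescribe a shortest path in $\mathcal C$ to $\Gamma$, continued along the longer part of $\Gamma$. Its length is at most $C(|x-y|+\ell^2)$.

Let $t_2$ be the last multiple of $T_*$ before $t-t_1-1$. By (O3) and the assumption on $t$, except with probability $e^{-n^c}$, the process $\xi^x$ is ready at time $t_2$ on $9/10$ of that part of $\Gamma$.

Thus at least $\ell/2$ blocks contain both a particle of $\xi^x_{t_2}$ and a particle of the reversed process at time $t-t_1$. Among them, $c\ell$ are disjoint. The marks between times $t_2$ and $t-t_1$ join the two particles in each of these blocks, independently, with probability at least $c$. Any such connection gives $y\in\xi^x_t$. ∎

## Appendix: Proof of Lemma 7

We use Talagrand's inequality [24]. If $f$ is a $\{0,1\}$-valued function of countably many fair bits, with influences $I_b$, then
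$$\sum_bI_b\ge c\operatorname{Var}(f)\log\big(1/\max_bI_b\big).$$

*Cells.* In setting (i), a cell is a nonconstant rate, and $Z_i$ is the indicator that rate $i$ takes its best value.

In setting (ii), cut time into slabs of small constant length, with the integers among the endpoints. A cell is a site or an oriented edge, together with a slab. Let $Z_i$ be the number of arrows in cell $i$, or minus its number of recovery marks.

For an increasing $\{0,1\}$-valued $f$, put $J_i(f)=\operatorname{Cov}(f,Z_i)$. In (ii), this is the expected number of pivotal marks in the cell. Russo's formula, Bessel's inequality and Cauchy–Schwarz give
$$\partial_sE_sf\ge c\sum_iJ_i(f),\qquad\sum_iJ_i(f)^2\le C,\qquad|J_i(f)-J_i(f')|\le C\|f-f'\|_2.\tag{14}$$

*Encoding by bits.* Put $\Lambda=1$ in (i) and $\Lambda=\log\log t$ in (ii). We encode the cells by fair bits so that
$$\max_bI_b\le C\max_iJ_i,\qquad\sum_bI_b\le C\Lambda\sum_iJ_i+\mathrm{err},\tag{15}$$
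where $\mathrm{err}=0$ in (i) and $\mathrm{err}\le t^{-2}$ in (ii).

In (i), write each rate as a monotone function of a uniform variable. Flipping the $j$-th binary digit changes the rate with probability at most $C2^{-j}$. The best and worst values have probabilities bounded below, so this bit has influence at most $C2^{-j}J_i$.

In (ii), encode the number $\mathsf N$ of marks in a cell in the same way. Let $\Delta_n$ be the mean effect on $f$ of passing from $n$ to $n+1$ marks. Then $J_i\asymp\sum_nP(\mathsf N=n)\Delta_n$. The $j$-th digit has influence at most
$$2\sum_n\min\big(2^{-j},P(\mathsf N>n)\big)\Delta_n\le CJ_i.$$
Summing over $j$ gives at most $C\sum_nP(\mathsf N=n)\log(n+2)\Delta_n$.

Next, encode the time of each mark by its binary digits within its slab. Declare two marks of a slab adjacent if they involve a common site. Since the slabs are short, the sizes of the resulting clusters have exponential tails. The function $f$, and the pivotality of a mark, depend on the times only through the order within each cluster.

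Flipping the $j$-th digit of a time can change $f$ only if two things happen. Another mark of the cluster must lie within $2^{-j}$, in units of the slab length. And the moved mark must be pivotal, before or after the flip.

Given the orders, in a cluster of size $\kappa$, the first condition has probability at most $2\kappa2^{-j}$. So each such digit has influence at most $2J_i$. The digits of one mark have total influence at most $CE[\mathbf 1_{\text{pivotal}}\log(2\kappa)]$.

There are at most $t^C$ cells. Values of $n$ or $\kappa$ above $(\log t)^2$ therefore contribute at most $t^{-2}$. This proves (15).

*Averaging over translations.* Let $n=\lfloor\sqrt N\rfloor$. For $0\le m\le n$, let $f_m$ be the indicator of $\bigcup_{|j|\le mn}\mathcal A_j$. Suppose that the lemma fails. Then, by monotonicity, every $Ef_m$ lies in $[N^{-a},1-N^{-a}]$ throughout the parameter interval $[s,s+\varepsilon]$.

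At each parameter value, at least half of the indices $0<m<n$ satisfy $E(f_{m+1}-f_{m-1})\le C/n$. For $|j|\le n$, the translate of $f_m$ by $j$ lies between $f_{m-1}$ and $f_{m+1}$. So, for these $m$, (14) shows that $J_i(f_m)$ differs by at most $Cn^{-1/2}$ from its value at each of $2n+1$ translates of cell $i$.

By (14) again, one of those values is at most $Cn^{-1/2}$. Hence $\max_iJ_i(f_m)\le Cn^{-1/2}$.

For these $m$, Talagrand's inequality, (14) and (15) give
$$\partial_s\log\frac{E_sf_m}{1-E_sf_m}\ge\frac{c\log N}{\Lambda}.$$
For the other indices, the derivative is nonnegative. Summing over $m$ and integrating, we get
$$c\varepsilon n\,\frac{\log N}{\Lambda}\le2na\log N.$$
This is false when $a$ is a small enough multiple of $\varepsilon/\Lambda$. ∎
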